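\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathop{\mathbf E}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\pa}{\mathrm{par}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\cO}{\mathcal O}
\newcommand{\id}{\mathbb I}
\newcommand{\one}{\mathbf 1}

\title{Proofs of Space Against Quantum Storage}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

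We construct a proof of space that remains sound when the cheating prover stores an arbitrary quantum state and queries the random oracle in superposition. The honest prover is classical, makes $O(n\log n)$ oracle calls once, and then stores $(1+\eps)n$ words of $w$ bits. A prover that stores $S$ qubits and answers after $d$ rounds of parallel quantum queries is rejected with overwhelming probability unless $S/w+d>(1-\eps)n$. This tradeoff is optimal for the protocol, including its leading constant. Guarantees of this strength were known only against classical provers. The general reductions for quantum advice stop applying once the product of storage and query count exceeds the cost of initialization.

Our main tool bounds the norm of a quantum computation that passes through a small memory from time to time. To apply it, one only has to exhibit a shallow classical decision tree for a pebbling problem. We combine it with an extractor for Merkle commitments that leaves the oracle classical.

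We also show that the classical reduction from proofs of space to pebbling is false for quantum storage. There is a graph on $N$ nodes whose labels cannot be recovered from $Nw/2$ classical bits in $o(N^{1/6})$ rounds, even with quantum queries. Yet any one of its labels can be recovered with certainty, in a single round, from a reusable state of $O(N^{17/18}w^2\log N)$ qubits.

\section{Introduction}

A proof of space lets a weak verifier check that a prover has set aside a large amount of storage. In an initialization phase, the prover computes a long table from a hash function and commits to it. In a later execution phase, it must quickly open randomly chosen entries. The table has a short description, so all that stops the prover from erasing it is the time needed to compute it again. Dziembowski, Faust, Kolmogorov and Pietrzak~\cite{DFKP15} introduced these protocols as a replacement for proofs of work, and later constructions~\cite{AAC17,Fis19} underlie the Chia and Filecoin blockchains. Since they are built from hash functions alone, one would hope that proofs of space can be made secure against quantum computers.

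In most constructions the table consists of the \emph{labels} of a directed acyclic graph, where each label is the hash of the labels of its parents. A prover that stores only whole labels is playing a pebbling game on the graph, and a series of works found graphs for which this game is hard~\cite{DFKP15,RD16,Fis19,Rey24}. The restriction to whole labels is not harmless in every setting~\cite{dRER26}. However, when time is measured in rounds of parallel queries, Pietrzak~\cite{Pie19} proved that arbitrary classical provers in the random oracle model do essentially no better than pebbling ones. His proof uses the \emph{ex post facto} method~\cite{DNW05,AS15}. It runs the prover on all challenges side by side and reads the queries. Any label that is used before it has been computed must have come from storage.

Neither step is available for a quantum prover. Its queries cannot be read, and its stored state cannot be copied to answer many challenges side by side. The first difficulty has been overcome for proofs of sequential work~\cite{CFHL21,BLZ21}, where the prover has no stored state. The second is more serious. One can reuse a quantum state by answering challenges one after another, but that takes so many rounds that the prover could have computed the whole table honestly.

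The general methods for quantum advice meet exactly this obstacle. Chung, Guo, Liu and Qian~\cite{CGLQ20}, Liu~\cite{Liu23}, and Hhan, Jo and Liu~\cite{HJL26} replace an algorithm with $S$ qubits of advice and $T$ queries by an experiment without advice that makes at least about $ST$ queries. If the table can be computed with $N$ queries, this says nothing once $ST\ge N$. For a proof of space with nearly linear initialization, and $S$ a constant fraction of the table, it therefore handles only polylogarithmic $T$.

Other work on quantum space addresses different questions. Blocki, Holman and Lee~\cite{BHL22} study adversaries that follow a reversible pebbling strategy. Hao, Huang and Liu~\cite{HHL26} obtain a one-phase proof of working memory, with a polynomial gap in time. Ding and Zhandry~\cite{DZ26} bound what a small quantum memory can output without further queries. In the proofs of quantum memory of~\cite{HMOY25}, the honest prover is itself quantum. To our knowledge, it has remained open whether any proof of space with guarantees like Pietrzak's is secure against quantum storage.

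In this paper we show that one is (Theorem~\ref{thm:main}). The protocol is that of~\cite{DFKP15}, run on a depth-robust graph on $n$ nodes followed by $O(\log n)$ layers of expanders. For every constant $\eps>0$, a quantum prover with $S$ qubits of storage and $d$ rounds of queries needs
\[
S/w+d>(1-\eps)n .
\]
The word length $w$ only has to be a large constant times the logarithm of the total number of queries.

We do run the prover on many challenges one after another, but we keep track of the fact that the computation returns to an $S$-qubit register between challenges. We expand it as a sum over \emph{histories}, which record the labels computed in each round. Our \emph{bottleneck bound} says that this sum is exponentially small if a shallow classical decision tree can find, in every history, a point where too many labels had to cross the small register. For stacked expanders such a tree comes from the interval-halving argument used in pebbling tradeoffs~\cite{LT82,RD16}.

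The commitment needs a new argument as well. Known extractors for Merkle trees~\cite{CMS19,DFMS22a,DFMS22b} replace the hash function by Zhandry's compressed oracle~\cite{Zha19}. That oracle is a large quantum memory that has seen the whole table, so a bound on the prover's own storage no longer applies directly. We give an extractor after which the oracle is again a classical function, with a distribution that we can compare pointwise to the uniform one.

One might expect that the expanders are an artifact of our proof, and that Pietrzak's reduction extends to quantum storage for every graph. It does not. We show that any one of $N$ decision trees of depth $L$ can be evaluated on demand in a \emph{single} round of queries, from a state that holds only about $(NL)^{2/3}$ partial computations (Theorem~\ref{thm:attack}). On a disjoint union of depth-robust graphs, classical storage obeys the pebbling bound even with quantum queries, while quantum storage beats it polynomially in both space and rounds (Corollary~\ref{cor:separation}). Liu~\cite{Liu23} separated quantum from classical advice relative to a random oracle using a search problem with many valid answers. Here the answer is unique and the problem is ordinary iterated hashing.

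\paragraph{Road-map}
Section~\ref{sec:histories} proves the bottleneck bound. Section~\ref{sec:labels} applies it to the labels of stacked graphs. Section~\ref{sec:protocol} gives the protocol and proves its soundness, using the extractor constructed in Section~\ref{sec:extract}. Section~\ref{sec:attack} shows what quantum storage can do on other graphs.

\section{Preliminaries}

Logarithms are to base 2. We write $\norm{\cdot}$ for the operator norm and $\norm{\cdot}_F$ for the Frobenius norm. A \emph{contraction} is a linear map of operator norm at most 1. Throughout, $Y=\{0,1\}^w$ and $m=2^w$. Constants in $O(\cdot)$ may depend on the fixed parameters $\eps$ and $\gamma$. We need two kinds of graphs.

\begin{proposition}[Extremely depth-robust graphs~\cite{ABP18}]\label{prop:dr}
For every $\gamma>0$ and all sufficiently large $n$, there is a directed acyclic graph on $n$ nodes, of indegree $O(\log n)$, in which every set $\Gamma$ of nodes contains a directed path with at least $|\Gamma|-\gamma n$ nodes.
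\end{proposition}

\begin{proposition}\label{prop:exp}
For every $\gamma\in(0,1)$ and every $n$, there is a bipartite graph with $n$ nodes on each side and right degree at most $\lceil 2/\gamma^2\rceil$, in which every set of at least $\gamma n$ right nodes has more than $(1-\gamma)n$ neighbors.
\end{proposition}

\begin{proof}
Let each right node pick $\lceil2/\gamma^2\rceil$ independent random neighbors. The probability that some two sets of size at least $\gamma n$, on opposite sides, have no edge between them is at most $4^n\exp(-2n)<1$.
\end{proof}

\subsection{Graph labelings}

Let $G$ be a directed acyclic graph with node set $V$. We write $\pa(v)$ and $\ch(v)$ for the sets of parents and children of $v$. An \emph{oracle} for $G$ is a function $H$ that assigns a value in $Y$ to each pair $(v,y)$ with $v\in V$ and $y\in Y^{\pa(v)}$. A \emph{labeling} is any $\ell\in Y^V$. A node $v$ is a \emph{fault} of $\ell$ if
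\[
\ell_v\ne H(v,\ell_{\pa(v)}).
\]
The \emph{honest labeling} is the unique one without faults.

\subsection{Quantum responders}

A \emph{round} of $q$ queries is the diagonal unitary $\cO_H$ that multiplies a basis state whose query register holds $(x_1,b_1),\dots,(x_q,b_q)$ by $(-1)^{\sum_i b_i\cdot H(x_i)}$, where $b_i\in Y$. Up to Hadamard gates, this XORs each $H(x_i)$ into a register. A slot with $b_i=0$ is idle. Note that $\cO_H^\dagger=\cO_H$.

A \emph{challenge} $c$ is a tuple of nodes. On challenge $c$, an \emph{$(S,d,q)$-responder} applies
\[
A_c=\mathsf U_{c,d}\,\cO_H\cdots \mathsf U_{c,1}\,\cO_H\,\mathsf U_{c,0}
\]
to its stored state and measures an output register. Here $\mathsf U_{c,0}$ is an isometry from $\mathbb C^{2^S}$ into a workspace of any finite dimension, the other $\mathsf U_{c,t}$ are unitary, and none of them depends on $H$. Since the workspace is unrestricted, this covers algorithms with intermediate measurements. The stored state may depend on $H$ arbitrarily.

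Given a labeling $\ell$, let $\Pi_c$ project the output register onto the tuple of labels of $c$, and let
\[
M_c=A_c^\dagger\,\Pi_c\,A_c .
\]
On stored state $\rho$, the responder outputs these labels with probability $\mathrm{tr}(M_c\rho)$. Its best success probability on a random challenge is therefore $\norm{\E_cM_c}$.

\subsection{Proofs of space}

A proof of space is a two-phase protocol with classical messages and a classical verifier, in which both parties have access to a random oracle. A \emph{quantum $(S,d,Q)$-prover} may use any amount of memory within each phase. It passes at most $S$ qubits from initialization to execution and discards everything else. Any classical data that it keeps count toward $S$. During execution it makes at most $d$ rounds of queries. The total number of queries, by both parties over both phases, is at most $Q$. Computation that does not involve the oracle is free.

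\section{Query histories and memory bottlenecks}\label{sec:histories}

In this section $G$ is any directed acyclic graph. Fix $Z\subseteq V$ and $z\in Y^Z$, and put $V^\circ=V\setminus Z$. Every oracle $H$ has a unique labeling $\ell$ that equals $z$ on $Z$ and has no faults in $V^\circ$.

We sample the pair $(H,\ell)$ in the opposite order. Choose independent uniform labels $\ell_v$ for $v\in V^\circ$, set $\ell_Z=z$, and choose an independent uniform oracle $H^\emptyset$. Let $x_v=(v,\ell_{\pa(v)})$. For $R\subseteq V^\circ$, obtain $H^R$ from $H^\emptyset$ by changing the value at $x_v$ to $\ell_v$ for every $v\in R$. Finally let $H=H^{V^\circ}$. Taking the nodes in topological order, each change overwrites one entry of a uniform function $H^\emptyset(v,\cdot)$, at an independently chosen position, with a fresh uniform value. So $H$ is uniform and $\ell$ is its labeling.

Write $\cO^R=\cO_{H^R}$. This operator does not depend on $\ell_u$ if $R$ contains neither $u$ nor a child of $u$.

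\begin{definition}
A \emph{program} is a product
\[
P=W_TD_TW_{T-1}\cdots W_1D_1W_0
\]
in which the $W_t$ are contractions that do not depend on $H$ or $\ell$. Each step $t$ is either a \emph{query step}, where $D_t=\cO_H$ is a round of $q\ge1$ queries, or a \emph{check} of a fixed tuple $c$, where $D_t=\Pi_c$.

An index $s$ is a \emph{bottleneck} if $W_s$ has rank at most $2^S$. A \emph{scan} is one of the two sequences of steps $(s+1,s+2,\dots,T)$ and $(s,s-1,\dots,1)$ that lead away from a bottleneck $s$.
\end{definition}

For $B\subseteq V^\circ$ define $\Delta^B=\sum_{R\subseteq B}(-1)^{|B\setminus R|}\cO^R$. By M\"obius inversion,
\begin{equation}\label{eq:mobius}
\cO^R=\sum_{B\subseteq R}\Delta^B .
\end{equation}
A \emph{history} is any sequence $\mathbf B=(B_1,\dots,B_T)$ of subsets of $V^\circ$ with $B_t=\emptyset$ at every check. Let $P_{\mathbf B}$ be $P$ with $D_t$ replaced by $\Delta^{B_t}$ at each query step. For a real function $f$ on histories, let $P[f]=\sum_{\mathbf B}f(\mathbf B)P_{\mathbf B}$. Then $P[1]=P$. A history plays the role of a classical transcript.

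\begin{definition}
In a history, node $u$ is \emph{hit} at step $t$ if $u\in B_t$. It is \emph{used} at step $t$ if a child of $u$ is hit at step $t$, or if step $t$ checks a tuple containing $u$. Along a given scan, a node $u\in V^\circ$ is \emph{guessed at step $t$} if $t$ is the first step of the scan at which $u$ is used, and $u$ is not hit at any earlier step of the scan.

An \emph{$e$-certificate} consists of a scan, a set $U\subseteq V^\circ$ of $e$ nodes, and steps $(t_u)_{u\in U}$. It is \emph{valid} for a history if each $u\in U$ is guessed at step $t_u$ along that scan.
\end{definition}

Histories interfere, so we cannot simply split them according to their certificates. For an arbitrary set of histories with indicator $f$, the norm of $P[f]$ may be huge. The sets that we can control are \emph{boxes}, by which we mean indicators of the form $\prod_t\one[B_t\subseteq R_t]$.

\begin{lemma}\label{lem:box}
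Let $f$ indicate the histories for which a fixed $e$-certificate is valid, and let $g$ be a box. Then
\[
\E\norm{P[fg]}^2\le 2^S(4q/m)^e .
\]
\end{lemma}

\begin{proof}
All $\Delta^B$ and $\Pi_c$ are Hermitian, so taking adjoints reverses the order of the steps. We may therefore assume that the scan is $(s+1,\dots,T)$. We may also assume that $f\ne0$. Then no check strictly between $s$ and $t_u$ contains $u$, and if step $t_u$ is a check then it does contain $u$.

Let $U_t=\{u\in U:t_u=t\}$. Take the sets $R_t$ that define $g$, and delete $\{u\}\cup\ch(u)$ from $R_t$ whenever $u\in U$ and $s<t<t_u$. Now $fg$ indicates that, at every query step, $B_t$ is contained in $R_t$ and meets $\ch(u)$ for each $u\in U_t$. These conditions concern one step at a time. Hence $P[fg]=W_TD_T'\cdots D_1'W_0$, where $D_t'=D_t$ at checks. At query steps, inclusion--exclusion and~\eqref{eq:mobius} give
\begin{equation}\label{eq:step}
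D_t'=\sum_{U'\subseteq U_t}(-1)^{|U'|}\,\cO^{R_t\setminus\ch(U')},
\end{equation}
where $\ch(U')$ is the set of all children of nodes in $U'$.

Each $D_t'$ is diagonal. We claim that its entry at a basis state $\xi$ satisfies
\begin{equation}\label{eq:list}
|D_t'(\xi)|^2\le 4^{|U_t|}\prod_{u\in U_t}\one[\ell_u\in L_u(\xi)],
\end{equation}
where $L_u(\xi)$ is a set of at most $q$ strings determined by $\xi$ alone. At a check, let $L_u(\xi)$ contain the value of an output position assigned to $u$. At a query step, let $L_u(\xi)$ consist of the $u$-components of those queries in $\xi$ that are addressed to children of $u$. If $\ell_u\notin L_u(\xi)$, then $\xi$ does not query $x_v$ for any child $v$ of $u$. The terms of~\eqref{eq:step} for $U'$ and $U'\mathbin{\triangle}\{u\}$ then cancel at $\xi$. This proves~\eqref{eq:list}.

Let $X_s=W_s$, and let $X_t=W_tD_t'X_{t-1}$ for $t>s$. We have $\norm{X_s}_F^2\le2^S$ because $s$ is a bottleneck. If $s<t'<t_u$ then $D_{t'}'$ does not depend on $\ell_u$. So $X_{t-1}$ does not depend on the labels of $U_t$. Averaging~\eqref{eq:list} over those labels gives
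\[
\E\norm{X_t}_F^2\le\sum_\xi\E\Big[|D_t'(\xi)|^2\,\norm{\bra\xi X_{t-1}}^2\Big]\le(4q/m)^{|U_t|}\,\E\norm{X_{t-1}}_F^2 .
\]
Thus $\E\norm{X_T}_F^2\le2^S(4q/m)^e$. For $t\le s$ the set $U_t$ is empty, so $D_t'$ is a contraction. Therefore $\norm{P[fg]}\le\norm{X_T}_F$.
\end{proof}

A \emph{test} $(\Gamma,I)$ asks whether some node of the set $\Gamma$ is hit at some step in the set $I$.

\begin{theorem}[\textbf{Bottleneck Bound}]\label{thm:bottleneck}
Suppose that a decision tree making at most $K$ tests outputs a valid $e$-certificate on every history of the program $P$. Then
\[
\E_H\norm{P}\le 3^K\,2^{S/2}\,(4q/m)^{e/2}.
\]
\end{theorem}

\begin{proof}
The indicator of the answer ``no'' to a test is a box. The indicator of ``yes'' is the difference of two boxes, and a product of boxes is a box. So the indicator of a leaf reached after $j$ answers ``yes'' is a signed sum of $2^j$ boxes. By induction on the depth, the sum of $2^j$ over all leaves is at most $3^K$.

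The indicator of a reachable leaf is unchanged if we multiply it by the indicator $f$ of the certificate output there. Summing over these leaves writes the constant function 1 as a signed sum of at most $3^K$ functions $fg$ of the kind in Lemma~\ref{lem:box}. The theorem follows from the triangle inequality and Jensen's inequality.
\end{proof}

The length of the program enters this bound only through $K$. Two simple facts help in building the decision trees.

\begin{lemma}\label{lem:guess}
Fix a scan.
\begin{enumerate}
\item[(a)] For any $u\in V^\circ$, one can decide whether $u$ is guessed, and at which step, with $\lceil\log(T+1)\rceil+1$ tests.
\item[(b)] Suppose that every node of a directed path lies in $V^\circ$ and is used along the scan, but is not guessed. Then the first uses of these nodes occur at distinct steps.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), binary search with tests $(\ch(u),I)$ finds the first step at which a child of $u$ is hit, if there is one. The checks are known, so this determines the first use of $u$. One more test decides whether $u$ is hit earlier. For (b), let $u\to v$ be an edge of the path. Since $v$ is not guessed, it is hit strictly before its first use, and $u$ is used at that step. So the first uses are strictly ordered along the path.
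\end{proof}

\section{Labels of stacked graphs}\label{sec:labels}

Fix $\eps\in(0,1)$ and put $\gamma=\eps/6$. Let $k$ be the least power of two with $k\ge n/\gamma$, and let $h=\log(2k)$. The graph $G_{n,\eps}$ has layers $V_0,\dots,V_h$ of $n$ nodes each. Layer $V_0$ carries the graph of Proposition~\ref{prop:dr}. For $j\ge1$, the edges from $V_{j-1}$ to $V_j$ form the graph of Proposition~\ref{prop:exp}, with $V_j$ as its right side. We call the nodes of $V_h$ \emph{outputs}. The graph has $N=O(n\log n)$ nodes and $O(n\log n)$ edges. It is a close relative of the graphs of Ren and Devadas~\cite{RD16} and Fisch~\cite{Fis19}.

\subsection{The tradeoff between storage and rounds}

\begin{theorem}\label{thm:labels}
For every $\eps\in(0,1)$ there are constants $\eta,C>0$ such that the following holds for all sufficiently large $n$. Let $w\ge C\log(nq)$, let $S/w+d\le(1-\eps)n$, and let $\kappa\ge1$. Fix an $(S,d,q)$-responder for $G_{n,\eps}$. All but a $2^{-\eta nw}$ fraction of oracles $H$ have the following property. For every labeling with at most $\eta n$ faults and every stored state, the responder outputs the labels of a uniformly random $c\in V_h^\kappa$ with probability at most
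\[
\Big(\frac S{nw}+\eps\Big)^\kappa+2^{-\eta w}.
\]
\end{theorem}

Put $e=\lceil S/w+\gamma n\rceil$. For large $n$ we have
\begin{equation}\label{eq:e}
e\le S/w+2\gamma n\qquad\text{and}\qquad e+d\le(1-4\gamma)n .
\end{equation}
We derive the theorem from the next lemma, which is proved in Section~\ref{sec:halving}. As in~\cite{Liu23,HJL26}, we study a high power of the success operator.

\begin{lemma}\label{lem:product}
Under the hypotheses of Theorem~\ref{thm:labels}, fix $Z$ and $z$ with $|Z|\le\gamma n$. If the challenges $c_1,\dots,c_k$ together contain at least $e+3\gamma n$ distinct outputs, then
\[
\E_H\norm{M_{c_k}\cdots M_{c_1}}\le2^{-\gamma nw/3}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:labels} from Lemma~\ref{lem:product}]
Let $\eta=\gamma^2/12$ and $\sigma=e/n+3\gamma$. By~\eqref{eq:e}, $\sigma\le\min\{1,\,S/(nw)+5\gamma\}$. Fix $Z$ and $z$ with $|Z|\le\eta n$, and let $M=\E_cM_c$.

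The probability that $k$ random challenges contain fewer than $\sigma n$ distinct outputs is at most $2^n\sigma^{\kappa k}$, by a union bound over subsets of $V_h$. Since $M$ is Hermitian and each $M_c$ is a contraction,
\begin{equation}\label{eq:power}
\norm M^k=\norm{M^k}\le\E_{c_1,\dots,c_k}\norm{M_{c_k}\cdots M_{c_1}}\le2^n\sigma^{\kappa k}+X,
\end{equation}
where $X$ is the contribution of the sequences covered by Lemma~\ref{lem:product}. By Markov's inequality, $X\le2^{-\gamma nw/6}$ for all but a $2^{-\gamma nw/6}$ fraction of $H$. For these $H$, take $k$-th roots and use $n/\gamma\le k\le2n/\gamma$ to get
\[
\norm M\le2^{\gamma}\sigma^\kappa+2^{-\eta w}\le(\sigma+\gamma)^\kappa+2^{-\eta w}\le\Big(\frac S{nw}+\eps\Big)^\kappa+2^{-\eta w}.
\]
Every labeling with at most $\eta n$ faults arises from one of at most $2^{N+\eta nw}$ pairs $(Z,z)$. When $C$ is large enough, $2^{N+\eta nw}\,2^{-\gamma nw/6}\le2^{-\eta nw}$, so a union bound finishes the proof.
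\end{proof}

\begin{remark}\label{rem:tight}
Both leading constants are optimal. A responder that stores $\lfloor S/w\rfloor$ outputs succeeds with probability $(\lfloor S/w\rfloor/n)^\kappa$ without any queries. One that stores the first $\lfloor S/w\rfloor$ labels of $V_0$ can recompute all labels in $n-\lfloor S/w\rfloor+h$ rounds of $n$ queries.
\end{remark}

\subsection{Finding a certificate, and the proof of Lemma~\ref{lem:product}}\label{sec:halving}

\begin{proof}[Proof of Lemma~\ref{lem:product}]
Write $M_c=(A_c^\dagger\Pi_c)(\Pi_cA_c)$. This makes $M_{c_k}\cdots M_{c_1}$ a program consisting of $2k=2^h$ \emph{blocks}, each with $d$ query steps and one check. It has $T=O(n^2)$ steps. Both ends of the program are bottlenecks. So is each junction between two factors, where the contraction is $\mathsf U_{c_{i+1},0}\mathsf U_{c_i,0}^\dagger$.

Consider the intervals obtained by repeatedly halving the sequence of blocks. Such an interval begins at a bottleneck if it has at least two blocks, and a single block has a bottleneck at one of its ends. In either case the steps of the interval form an initial part of a scan, which we call \emph{its scan}.

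Given a history, the decision tree finds intervals $I_h\supset I_{h-1}\supset\cdots$, where $I_j$ has $2^j$ blocks and
\begin{equation}\label{eq:invariant}
\text{at least $e+3\gamma n$ nodes of $V_j$ are used during $I_j$.}
\end{equation}
The interval $I_h$ is the whole program, and it satisfies~\eqref{eq:invariant} because of the checks. Given $I_j$ with $j\ge1$, the tree makes $2n$ tests to learn which nodes of $V_j$ are hit in each half of $I_j$. If some half has at least $\gamma n$ such nodes, it becomes $I_{j-1}$. By Proposition~\ref{prop:exp}, more than $(1-\gamma)n$ nodes of $V_{j-1}$ are then used during $I_{j-1}$, which gives~\eqref{eq:invariant} by~\eqref{eq:e}. If neither half qualifies, or if $j=0$, the descent stops.

\begin{claim}
If the descent stops at $I_j$, then at least $e$ nodes of $V_j$ are guessed along its scan.
\end{claim}

\begin{proof}[Proof of Claim]
Suppose that $j\ge1$. Fewer than $2\gamma n$ nodes of $V_j$ are hit during $I_j$, and at most $\gamma n$ lie in $Z$. By~\eqref{eq:invariant}, at least $e$ nodes of $V_j\cap V^\circ$ are used during $I_j$ and never hit during $I_j$. All of them are guessed.

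Suppose that $j=0$. More than $(1-2\gamma)n$ nodes of $V_0\cap V^\circ$ are used during the single block $I_0$. Let $\Gamma$ consist of those that are not guessed. Checks contain only outputs, so each node of $\Gamma$ is first used at one of the $d$ query steps of $I_0$. By Lemma~\ref{lem:guess}(b), every directed path in $\Gamma$ has at most $d$ nodes. Proposition~\ref{prop:dr} gives $|\Gamma|\le d+\gamma n$. At least $(1-3\gamma)n-d\ge e$ guessed nodes remain.
\end{proof}

The tree now applies Lemma~\ref{lem:guess}(a) to each node of $V_j\cap V^\circ$ and outputs $e$ guessed nodes with their steps. It makes $K\le2nh+n(\lceil\log(T+1)\rceil+1)=O(n\log n)$ tests. Since $e\le n$ and $ew\ge S+\gamma nw$, Theorem~\ref{thm:bottleneck} gives
\[
\E_H\norm{M_{c_k}\cdots M_{c_1}}\le3^K(4q)^{n/2}\,2^{-\gamma nw/2}\le2^{-\gamma nw/3}
\]
when $C$ is large enough.
\end{proof}

\section{The proof of space}\label{sec:protocol}

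Fix $\eps\in(0,1)$ and a security parameter $\lambda\ge1$, and let $n$ be a power of two. We use the graph $G=G_{n,\eps/2}$, which has $N$ nodes. Let $\eta$ be the constant of Theorem~\ref{thm:labels} for $\eps/2$.

Fix a full binary tree of depth $O(\log n)$ whose leaves are the nodes of $G$, such that the outputs are the leaves of a complete subtree just below the root. We speak of \emph{vertices} of this tree, to distinguish them from nodes of $G$. Each internal vertex $u$ has successors $u0,u1$ and its own random function $F_u:Y^2\to Y$. Let $F=(F_u)_u$, and let $\mathcal F$ be the set of all such families. The functions $H$ and $F_u$ are independent parts of one random oracle, obtained by domain separation.

A labeling extends to a Merkle tree by $\ell_u=F_u(\ell_{u0},\ell_{u1})$. An \emph{opening} of a leaf consists of its value and the values of the siblings along its path to the root. It is verified by recomputing the root.

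\begin{description}
\item[Initialization.] The prover computes the honest labeling and sends the root value $r$. The verifier picks $\kappa_0=\lceil2(\lambda+1)N/(\eta n)\rceil$ independent uniform nodes. The prover opens these nodes and their parents in $G$. The verifier checks the openings, and checks the labeling equation at each chosen node.
\item[Execution.] The verifier picks $\kappa=\lceil2(\lambda+1)/\eps\rceil$ independent uniform outputs. The prover opens them, and the verifier checks the openings against $r$.
\end{description}

The honest prover makes $O(n\log n)$ oracle calls during initialization. It keeps the output labels, the values of height at least $\log(4/\eps)$ in their subtree, and the value of the other successor of the root. This takes at most $(1+\eps)nw$ bits, and each opening during execution then needs $O(1/\eps)$ oracle calls. The honest prover is always accepted. The verifier receives $O(\lambda\log^3n)$ words during initialization and $O(\lambda\log n)$ words during execution.

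\begin{theorem}\label{thm:main}
For every $\eps\in(0,1)$ there is a constant $C$ such that the following holds for all sufficiently large powers of two $n$. Let $Q\ge n$ and $w\ge C\log Q$. If
\[
S/w+d\le(1-\eps)n,
\]
then every quantum $(S,d,Q)$-prover is accepted in both phases with probability at most $2^{-\lambda}+2^{-\eta w/2}$.
\end{theorem}

By Remark~\ref{rem:tight}, a classical prover with $S/w+d=n+O(\log n)$ can recompute the labels and the tree, so the tradeoff cannot be improved.

\paragraph{Proof outline}
We extract a partial labeling when the root is sent, and distinguish three cases.
\begin{description}
\item[A.] The labeling has many defects. Then initialization catches the prover.
\item[B.] It has few defects, but $H$ is one of the oracles that Theorem~\ref{thm:labels} excludes for the responder with $F$ built in.
\item[C.] It has few defects and $H$ is not excluded. Then execution catches the prover.
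\end{description}
Case B is the delicate one. Extraction disturbs $F$ and may correlate it with $H$, so we need to bound this correlation.

\subsection{Soundness from extraction}

\begin{definition}
A \emph{partial tree} $\tau$ consists of a set of \emph{expanded} internal vertices, closed under taking ancestors, together with a value $\tau_u\in Y$ for the root and for each successor of an expanded vertex. It is \emph{consistent} with $F$ if $F_u(\tau_{u0},\tau_{u1})=\tau_u$ for every expanded $u$.
\end{definition}

Consider any two-stage quantum algorithm that makes at most $Q$ queries to a uniform $F\in\mathcal F$. The first stage passes a classical root value $r$ and a quantum state to the second. The second stage outputs a list of claimed leaf values and accepts or rejects. It accepts only after it has verified an opening of each claim against $r$, using its oracle. We prove the following lemma in Section~\ref{sec:extract}.

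\begin{lemma}\label{lem:extract}
For every such algorithm there are a subprobability distribution $\mu$ on pairs $(\tau,F)$, with $\tau$ consistent with $F$, and states $\rho_{\tau,F}$, such that:
\begin{enumerate}
\item[(a)] $\mu(\tau,F)\le4^N/|\mathcal F|$ for every pair $(\tau,F)$.
\item[(b)] Draw $(\tau,F)$ from $\mu$, and run the second stage with oracle $F$ on the root value of $\tau$ and the state $\rho_{\tau,F}$. Let $p$ be the probability that it accepts and that $\tau$ gives each claimed leaf its claimed value. Then the original algorithm accepts with probability at most $p+O(NQ^2/\sqrt m)$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main} from Lemma~\ref{lem:extract}]
For fixed $F$, the prover's execution phase is an $(S,d,Q)$-responder: queries to $F$ become fixed unitaries, and the output consists of the opened labels. Call $(H,F)$ \emph{exceptional} if Theorem~\ref{thm:labels}, applied with $\eps/2$, excludes $H$ for this responder. At most a $2^{-\eta nw}$ fraction of all pairs are exceptional.

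For each fixed $H$, apply Lemma~\ref{lem:extract}. The first stage is the prover up to the moment when it sends $r$. The second stage is the rest of both phases, including the verifier, and its claims are all the opened labels. We bound the average of $p$ over $H$. Call a node $v$ \emph{defective} if $\tau$ gives no value to $v$ or to some parent of $v$ in $G$, or if these values violate the labeling equation at $v$.

\emph{Case A: more than $\eta n/2$ nodes are defective.} The event defining $p$ requires that none of the $\kappa_0$ nodes chosen during initialization is defective. These nodes are independent of $H$ and $\tau$. So this case contributes at most $(1-\eta n/(2N))^{\kappa_0}\le2^{-\lambda-1}$.

\emph{Case B: at most $\eta n/2$ nodes are defective and $(H,F)$ is exceptional.} Fix $H$ and $F$. To specify a consistent $\tau$ of this kind, first give its set of expanded vertices and its set of defective nodes, in at most $4^N$ ways. Then give its values at defective leaves and at unexpanded internal vertices, wherever it has them. The subtrees rooted at these vertices are disjoint and each contains a defective leaf, so there are at most $\eta n/2$ such values. The other leaf values follow from $H$ in topological order, and the values of expanded vertices then follow from $F$. Hence there are at most $4^N2^{\eta nw/2}$ choices of $\tau$. By Lemma~\ref{lem:extract}(a), this case contributes at most
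\[
2^{-\eta nw}\cdot4^N\cdot4^N2^{\eta nw/2}=16^N2^{-\eta nw/2}.
\]

\emph{Case C: at most $\eta n/2$ nodes are defective and $(H,F)$ is not exceptional.} Extend the leaf values of $\tau$ by zeros to a labeling $\ell$. Every fault of $\ell$ is defective. Given $H$, $F$ and $\tau$, the prover enters execution with some $S$-qubit state, and the challenge is independent of that state. The event defining $p$ requires it to output the values of $\ell$ on the challenge. By Theorem~\ref{thm:labels}, this case contributes at most
\[
(1-\eps/2)^\kappa+2^{-\eta w}\le2^{-\lambda-1}+2^{-\eta w}.
\]

Altogether, the acceptance probability is at most
\[
2^{-\lambda}+2^{-\eta w}+16^N2^{-\eta nw/2}+O(NQ^22^{-w/2}).
\]
Since $N=O(n\log n)$, $Q\ge n$ and $\eta<1/2$, this is at most $2^{-\lambda}+2^{-\eta w/2}$ when $C$ is large enough.
\end{proof}

\subsection{Extraction with a classical oracle}\label{sec:extract}

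We purify the oracle as in~\cite{Zha19}. Each entry $F_u(x)$ becomes a \emph{cell} $\mathbb C^Y$, initially in the uniform superposition $\ket+$. A query is diagonal in the standard basis of the cells. Controlled on the query position, it acts on a single cell.

For $y\in Y$, let $\ket{+_y}$ be the uniform superposition over $Y\setminus\{y\}$. Let $\theta=\arcsin(1/\sqrt m)$, so that $\ket+=\cos\theta\ket{+_y}+\sin\theta\ket y$. Let $\mathsf J_y$ be the rotation by $\theta$ of the plane spanned by $\ket y$ and $\ket{+_y}$ that takes $\ket+$ to $\ket{+_y}$, extended by the identity on the orthogonal complement. Applied to all cells of $F_u$, it removes the preimages of $y$ that the algorithm has not found.

The rows of $\mathsf J_y$ have many small negative entries, which are hard to control over $m^2$ cells. We therefore use
\[
\mathsf N_y=\cos\theta\,\id+\sin\theta\,\big(\ket{+_y}\bra y-\ket y\bra{+_y}\big)=\mathsf J_y\mathsf C_y=\mathsf C_y\mathsf J_y,
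\]
where $\mathsf C_y$ is the identity on the plane and multiplies its orthogonal complement by $\cos\theta$. Outside row $y$, the matrix $\mathsf N_y$ is a multiple of the noise operator that replaces a value by $y$ with probability $1/m$. Passing to a noise operator on states of low Fourier degree, in order to estimate by row sums, is a technique of Beame, Holman and Kornerup~\cite{BHK26}. Direct calculation gives
\begin{equation}\label{eq:rows}
\frac1m\Big(\sum_{b\in Y}|\bra a\mathsf N_y\ket b|\Big)^2\le
\begin{cases}1/(m-1)&\text{if }a\ne y,\\ 4/m&\text{if }a=y.\end{cases}
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:extract}]
Between the two stages, give the root the value $r$ and process the internal vertices from the top down. If $u$ has no value, measure its cells in the standard basis to obtain a function $F_u'$. If $u$ has the value $y$, apply $\mathsf N_y$ to each of its cells before measuring them. Since $\mathsf N_y$ is a contraction, this is a valid operation if we abort with the missing probability. Then look at the preimages of $y$ under $F_u'$.
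\begin{itemize}
\item If there is none, leave $u$ unexpanded.
\item If there is exactly one, expand $u$ and give its successors the two halves of that preimage as values.
\item If there are two or more, abort.
\end{itemize}
Unless it aborts, this produces a partial tree $\tau$, a classical oracle $F'$, and a state of the algorithm.

\begin{claim}\label{claim:hybrid}
Processing one more vertex changes the probability that there is no abort and the second stage accepts by $O(Q^2/\sqrt m)$.
\end{claim}

\begin{proof}[Proof of Claim]
Let $u$ be the vertex. Measuring its cells in the standard basis commutes with the second stage, so that measurement has no effect on the probability. Purify all earlier measurements, and let $\Psi_y$ be the part of the state in which there has been no abort and $u$ has value $y$. The value is recorded, so these parts remain orthogonal, and $\sum_y\norm{\Psi_y}^2\le1$. Each $\Psi_y$ arises from the initial state by at most $Q$ queries, interleaved with contractions that do not touch the cells of $u$. Write $\mathsf J,\mathsf C,\mathsf N$ for $\mathsf J_y,\mathsf C_y,\mathsf N_y$ applied to all these cells. We make three changes.

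First, we insert $\mathsf J$ before the second stage. Inserting it after the second stage would have no effect on acceptance. A single query $\cO$ touches one cell, so
\[
\norm{\mathsf J\cO\mathsf J^\dagger-\cO}\le2\norm{\mathsf J_y-\id}\le\delta,\qquad\text{where }\delta=3/\sqrt m .
\]
Moving $\mathsf J$ to the start of the second stage therefore changes the final vector by at most $Q\delta\norm{\Psi_y}$.

Second, we replace $\mathsf J$ by $\mathsf N=\mathsf J\mathsf C$. Choose an orthonormal eigenbasis of $\mathsf C_y$ containing $\ket+$, which has eigenvalue 1. In the product basis, $\Psi_y$ is supported on states in which at most $Q$ cells of $u$ differ from $\ket+$. So this changes the vector by at most $(1-\cos^Q\theta)\norm{\Psi_y}\le(Q/m)\norm{\Psi_y}$.

Third, we discard the part with two or more preimages. Let $\Pi_{\ge j}$ project onto the standard basis states in which at least $j$ cells of $u$ hold $y$. The contraction $\mathsf C$ commutes with $\Pi_{\ge2}$, so the discarded part has norm at most $\norm{\Pi_{\ge2}\mathsf J\Psi_y}$. The vector $\mathsf J\Psi_y$ arises from cells in state $\ket{+_y}$, none of which holds $y$, by the conjugated queries $\mathsf J\cO\mathsf J^\dagger$. A conjugated query changes the number of cells holding $y$ by at most one. It is also within $\delta$ of $\cO$, which preserves that number. If $a_{t,j}$ is the norm of the projection under $\Pi_{\ge j}$ after $t$ queries, it follows that
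\[
a_{t+1,j}\le a_{t,j}+\delta\,a_{t,j-1},\qquad a_{t,0}\le1,\qquad a_{0,1}=a_{0,2}=0 .
\]
Hence $\norm{\Pi_{\ge2}\mathsf J\Psi_y}\le Q^2\delta^2/2$.

Summing squares over the $m$ values of $y$, the three changes move the final vector by at most $Q\delta+Q/m+\sqrt m\,Q^2\delta^2/2=O(Q^2/\sqrt m)$.
\end{proof}

There are $N-1$ internal vertices, so the total loss is $O(NQ^2/\sqrt m)$. Once all are processed, the second stage runs with the classical oracle $F'$. Every opening that is valid under $F'$ agrees with $\tau$. Indeed, they agree at the root. If they agree at an internal vertex $u$ on the path, then $\tau_u$ has a preimage under $F_u'$. So $u$ is expanded, and the only preimage is $(\tau_{u0},\tau_{u1})$.

We now put the removed preimages back. For every internal vertex $u$ that has a value, independently replace each entry of $F_u'$ by $\tau_u$ with probability $1/m$. Call the result $F$. Let $\mu$ be the subprobability distribution of $(\tau,F)$, and let $\rho_{\tau,F}$ be the conditional state of the algorithm. The tree $\tau$ is still consistent with $F$.

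Given $\tau$ and $F'$, each entry changes with probability at most $1/m$, independently of the algorithm's state. By the hybrid argument~\cite{BBBV97}, the final states of the second stage under $F$ and $F'$ differ in norm by at most $2\sum_t\sqrt{\pi_t}$, where $\pi_t$ is the weight that query $t$ of the run with $F'$ puts on changed entries. Since $\E\pi_t\le1/m$, the expected difference is at most $2Q/\sqrt m$. This proves (b).

For (a), fix an outcome $(\tau,F')$. Let $\mathsf K_u=\mathsf N_{\tau_u}$ if $u$ has a value, and let $\mathsf K_u=\id$ otherwise. For $F''\in\mathcal F$, let $\psi_{F''}$ be the part of the purified final state of the first stage, run with oracle $F''$, in which the output is the root value of $\tau$. Its norm is at most 1. The probability of the outcome is
\[
\Big\lVert\sum_{F''}\psi_{F''}\prod_{u,x}\frac{\bra{F_u'(x)}\mathsf K_u\ket{F_u''(x)}}{\sqrt m}\Big\rVert^2
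\le\prod_{u,x}\frac1m\Big(\sum_{b\in Y}|\bra{F_u'(x)}\mathsf K_u\ket b|\Big)^2 .
\]
By~\eqref{eq:rows}, for fixed $\tau$ the law of $F'$ is dominated by a product measure with three kinds of factors.
\begin{itemize}
\item A cell of a vertex without a value is uniform on $Y$.
\item The cell $(\tau_{u0},\tau_{u1})$ of an expanded vertex $u$ has mass $4/m$ on the value $\tau_u$.
\item Every other cell of a vertex $u$ with a value is uniform on $Y\setminus\{\tau_u\}$.
\end{itemize}
The passage from $F'$ to $F$ leaves the first two kinds unchanged and makes the third uniform on $Y$. There are fewer than $N$ factors of the second kind, so $\mu(\tau,F)\le4^N/|\mathcal F|$.
\end{proof}

\section{Quantum storage on other graphs}\label{sec:attack}

Our lower bound used the fact that computing many outputs of $G_{n,\eps}$ with little memory takes a very long time. When each answer can be computed with little memory, quantum storage can hide the depth of that computation.

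\subsection{Evaluating decision trees in one round}

\begin{theorem}\label{thm:attack}
Let $g_1,\dots,g_N$, with $N\ge2$, be Boolean functions of a $Y$-valued oracle $H$, each computed by a decision tree of depth $L\ge1$. For some $\Lambda=O((NL)^{2/3}\log(NL))$, there are states $\ket{\psi_H}$ on $O(\Lambda Lw)$ qubits and an algorithm making one round of $2\Lambda$ queries with the following property. For every $H$ and every $c\in\{1,\dots,N\}$, given $c$ and $\ket{\psi_H}$, the algorithm outputs $g_c(H)$ with certainty and returns $\ket{\psi_H}$ unchanged.
\end{theorem}

The state is a superposition of partial computations that is restored after each use, like the catalysts of Belovs and Yolcu~\cite{BY23}. We index it by points of a torus, and give each tree $j$ its own cut through the torus, across which the state has relative sign $(-1)^{g_j}$. Near its cut, tree $j$ has been fully evaluated. Far from the cut, it has not been started. A translation carries every point across cut $c$ while barely changing its distance to the other cuts.

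\begin{proof}
Pad every path of every tree to length $L$. Let $D=\lceil(NL)^{2/3}\rceil$ and $\beta=\lceil2\sqrt{D\ln N}\,\rceil$. There are vectors $a_1,\dots,a_N\in\{\pm1\}^D$ with $|\langle a_i,a_j\rangle|\le\beta$ for all $i\ne j$. Indeed, by Hoeffding's inequality a random pair fails with probability at most $2/N^2$.

Let $\Omega=\mathbb Z_{2D}^D$. For offsets $r_j\in\mathbb Z_{2D}$ to be chosen and $\omega\in\Omega$, let $z_j(\omega)\in\{0,\dots,2D-1\}$ be the residue of $\langle a_j,\omega\rangle+r_j$. Let $\phi_j(\omega)=\one[z_j(\omega)\ge D]$, let $\delta_j(\omega)$ be the distance from $z_j(\omega)$ to the nearest multiple of $D$, and let
\[
t_j(\omega)=\min\big\{L,\ \max\{0,\ L+1-\lceil\delta_j(\omega)/\beta\rceil\}\big\}.
\]
Call $j$ \emph{active} at $\omega$ if $t_j(\omega)>0$, that is, if $\delta_j(\omega)\le L\beta$.

For fixed $\omega$ and independent uniform offsets, the indices are active independently. The expected number of active indices is at most $\nu=N(2L\beta+1)/D=O(D\sqrt{\log N})$. Let $\Lambda=\lceil\max\{6\nu,\ D\log(2D)+1\}\rceil$. By the Chernoff bound, at least $\Lambda$ indices are active with probability at most $2^{-\Lambda}<1/|\Omega|$. We can therefore fix offsets for which at most $\Lambda$ indices are active at every $\omega$. None of these choices depends on $H$.

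Let $\mathrm{tab}_H(\omega)$ be the $N\times L$ table whose row $j$ holds the first $t_j(\omega)$ answers received by tree $j$ on $H$, followed by zeros. Define
\[
\ket{\psi_H}=\frac1{\sqrt{|\Omega|}}\sum_{\omega\in\Omega}(-1)^{\sum_jg_j(H)\phi_j(\omega)}\ket\omega\ket{\mathrm{tab}_H(\omega)}.
\]
The point $\omega$ determines the active rows, so we only store those rows. This takes $D\lceil\log(2D)\rceil+\Lambda Lw=O(\Lambda Lw)$ qubits, and the table can be unpacked and repacked without queries.

Given $c$, put $\omega'=\omega+a_c$. This shifts $z_c$ by $D$, so $\phi_c$ flips and $t_c$ is unchanged. For $j\ne c$ it shifts $z_j$ cyclically by at most $\beta$. Hence $|t_j(\omega')-t_j(\omega)|\le1$. Moreover, if $\phi_j(\omega')\ne\phi_j(\omega)$, then $\delta_j(\omega)\le\beta$ and so $t_j(\omega)=L$. Consider the following unitary operation.
\begin{enumerate}
\item For each $j\ne c$ with $\phi_j(\omega')\ne\phi_j(\omega)$, apply the phase $(-1)^{g_j(H)}$. Row $j$ is complete, so it determines $g_j(H)$.
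\item For each $j$ with $t_j(\omega')\ne t_j(\omega)$, let $t$ be the larger of these two numbers. XOR the answer to query $t$ of tree $j$ into entry $(j,t)$.
\item Replace $\omega$ by $\omega'$.
\end{enumerate}
In step 2, the query position for row $j$ is determined by its first $t-1$ entries. These are present and are not modified, so all positions can be computed beforehand and uncomputed afterward. Each affected row is active at $\omega$ or at $\omega'$. Step 2 is therefore one round of at most $2\Lambda$ queries, and it turns $\mathrm{tab}_H(\omega)$ into $\mathrm{tab}_H(\omega')$.

After step 1, the exponent of the sign is
\[
g_c(H)\phi_c(\omega)+\sum_{j\ne c}g_j(H)\phi_j(\omega')\equiv g_c(H)+\sum_jg_j(H)\phi_j(\omega')\pmod2 .
\]
Translation permutes $\Omega$, so the operation maps $\ket{\psi_H}$ to $(-1)^{g_c(H)}\ket{\psi_H}$. Apply it controlled on a qubit in state $(\ket0+\ket1)/\sqrt2$, leaving the query slots idle when the control is 0. Measuring that qubit in the Hadamard basis gives $g_c(H)$ and leaves $\ket{\psi_H}$ intact.
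\end{proof}

\subsection{The pebbling bound fails for quantum storage}

Fix $\eps\in(0,1)$, put $\gamma=\eps/6$, and let $L$ be sufficiently large. Let $G^*$ be the disjoint union of $L^5$ copies of the $L$-node graph of Proposition~\ref{prop:dr}, so that it has $N=L^6$ nodes. The task is to output the honest label of a uniformly random node.

\begin{corollary}\label{cor:separation}
There is a constant $C$ for which the following statements hold for $G^*$.
\begin{enumerate}
\item[(a)] Let $w\ge C\log(Nq)$ and fix an $(S,d,q)$-responder. For all but a $2^{-\gamma Nw/6}$ fraction of $H$, it succeeds with probability at most $S/(Nw)+d/L+\eps$ on every \emph{classical} stored string.
\item[(b)] Some responder with $S=O(N^{17/18}w^2\log N)$, $d=1$ and $q=O(N^{7/9}w\log N)$ succeeds with certainty for every $H$, given a suitable \emph{quantum} stored state.
\end{enumerate}
In particular, both statements apply when $q=N$ and $w=\lceil2C\log N\rceil$.
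\end{corollary}

\begin{proof}
Each bit of a label is computed by a decision tree of depth $L$. Part (b) follows by using Theorem~\ref{thm:attack} once for each of the $w$ bit positions, in parallel.

For (a), let $e=\lceil S/w+\gamma N\rceil$, $k=\lceil N/\gamma\rceil$ and $\sigma=e/N+(d+1)/L+\gamma$. For large $L$ we have $\sigma\le S/(Nw)+d/L+3\gamma$, so we may assume that $\sigma\le1$. For nodes $c_1,\dots,c_k$, let $P$ be the program that maps each stored basis state $\ket a$ to $\ket a^{\otimes k}$, runs the responder on these $k$ challenges side by side, and checks all the answers. It has $d$ rounds of $kq$ queries, one check, and a bottleneck at the start. If $p_H$ is the success probability of the best classical string, then $p_H^k\le\E_{c_1,\dots,c_k}\norm P$.

Take $Z=\emptyset$, and suppose that the challenges contain at least $\sigma N$ distinct nodes. By Lemma~\ref{lem:guess}(b) and Proposition~\ref{prop:dr}, in any history each component of $G^*$ has at most $d+1+\gamma L$ nodes that are used but not guessed. So at least $e$ nodes are guessed, and Lemma~\ref{lem:guess}(a) finds them with $O(N\log L)$ tests. Theorem~\ref{thm:bottleneck} gives $\E_H\norm P\le2^{-\gamma Nw/3}$ when $C$ is large enough. As in~\eqref{eq:power}, for all but a $2^{-\gamma Nw/6}$ fraction of $H$ we get $p_H^k\le2^N\sigma^k+2^{-\gamma Nw/6}$. Hence
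\[
p_H\le\sigma+\gamma+2^{-\gamma^2w/12}\le\frac S{Nw}+\frac dL+\eps .\qedhere
\]
\end{proof}

\begin{remark}
Theorem~\ref{thm:main} concerns a single instance of the protocol, and Theorem~\ref{thm:attack} shows that it cannot extend to arbitrarily many. Every bit of an opening has a decision tree of depth $O(n\log n)$. A prover holding $b$ independent instances can therefore answer a challenge to any one of them in a single round, from $b^{2/3}\log(2b)\cdot\mathrm{poly}(n,w,\lambda)$ qubits. For a large enough polynomial $b$, this is far below the honest storage. The attack makes more queries than recomputing one instance would, so it affects security based on latency and says nothing about security based on total work.

Our results do not decide the quantum security of a single extremely depth-robust graph, as in~\cite{Pie19}, or of stacks with a constant number of layers, as in~\cite{Fis19}.
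\end{remark}

\end{document}
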